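\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\ic}{\mathcal{I}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Del}{H_{\mathrm{Del}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Base locus below the middle dimension]
{Noether-Lefschetz Theory with base locus below the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

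\begin{abstract}
Let $Z$ be a closed subscheme of a smooth complex projective variety $Y$ of dimension $m+1$, and let $X\subset Y$ be a very general smooth hypersurface through $Z$, of degree above an explicit bound. For $m=2r$, Di Gennaro and Franco described the integral classes of the $r$-cycles of $X$. We obtain such a description for $m=2r+1$, and prove it in integral Deligne cohomology. For every $m$, we also treat all middle cohomology classes supported on a divisor, with arbitrary coefficients.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Noether-Lefschetz type says that a very general hypersurface carries only the cycle classes that it is forced to carry. If the hypersurface must contain a given subscheme, these are the classes coming from the ambient variety and those lying on the subscheme.

Let $Y\subseteq\Ps^N$ be a smooth irreducible complex projective variety of dimension $m+1\geq 3$. Let $Z\subset Y$ be a closed subscheme, and let $\delta\geq0$ be such that $\ic_{Z,Y}(\delta)$ is globally generated; for $Z=\emptyset$ one may take $\delta=0$. We assume that the general member of $|H^0(Y,\ic_{Z,Y}(d))|$ is smooth for $d\gg0$. By \cite{OS} it is then smooth for all $d>\delta$, and $\dim Z\leq r:=\lfloor m/2\rfloor$. Let $Z_1,\dots,Z_\rho$ be the $r$-dimensional irreducible components of $Z$, with reduced structure. For a smooth projective variety $X$, write $NS_i(X;\bZ)$ for the image of the cycle map $A_i(X)\to H_{2i}(X;\bZ)\cong H^{2\dim X-2i}(X;\bZ)$.

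Suppose that $m=2r$, that $X\supset Z$ is very general of degree $d\geq\delta+1$, and that its vanishing cohomology is not purely of type $(r,r)$. Di Gennaro and Franco \cite{DGF} proved that
\begin{equation}\label{even}
NS_r(X;\bZ)=\left[NS_r(X;\bZ)\cap H^m(Y;\bZ)\right]\oplus\bZ Z_1\oplus\dots\oplus\bZ Z_\rho,
\end{equation}
and that the first summand spans $NS_{r+1}(Y;\bQ)$. They refined this in \cite{DGF2}, again for even $m$. The case of surfaces in $\Ps^3$ goes back to Lopez \cite{Lopez}.

For $m=2r+1$ the problem is of a different nature. Monodromy acts trivially on $H_{2r}(X;\bZ)\cong H_{2r}(Y;\bZ)$, and the classes cut from $Y$ form a subgroup of finite index. So the whole question is one of divisibility. For $Y=\Ps^4$ and $Z=\emptyset$ it is the conjecture of Griffiths and Harris \cite{GH} that $d$ divides the degree of every curve on $X$. Paulsen \cite{Paulsen}, building on work of Koll\'ar \cite{Kollar}, proved it in projective space for a set of degrees of positive density. The theorems of Green, Voisin and Nori (\cite{Green}, \cite{Voisin}, \cite{Nori}) control cycles in this range, but only up to torsion.

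Our main result is the integral statement for odd $m$, for all $Y$ and $Z$ as above. The classes of the $Z_j$ need not be independent in homology, and the direct sum in (\ref{even}) reappears in Deligne cohomology. Put $\Del(-):=H^{2r+2}_{\mathcal D}(-,\bZ(r+1))$, let $\cl:A_r(X)\to\Del(X)$ be the cycle map, and let $\iota:X\to Y$ be the inclusion. Denote by $\overline{NS}_{r+1}(Y;\bZ)$ the group of integral classes on $Y$ having a nonzero multiple in $NS_{r+1}(Y;\bZ)$.

\begin{theorem}\label{main}
Assume $m=2r+1$ and $d\geq\max\{2\delta,1\}+m+2$. Let $X\in|H^0(Y,\ic_{Z,Y}(d))|$ be very general. Then:

\smallskip
(a) the classes $\cl(Z_1),\dots,\cl(Z_\rho)$ are linearly independent modulo $\iota^*\Del(Y)$;

\smallskip
(b) $\cl(A_r(X))=\left[\cl(A_r(X))\cap\iota^*\Del(Y)\right]\oplus\bZ\cl(Z_1)\oplus\dots\oplus\bZ\cl(Z_\rho)$;

\smallskip
(c) $NS_r(X;\bZ)\subseteq\iota^*\overline{NS}_{r+1}(Y;\bZ)+\bZ Z_1+\dots+\bZ Z_\rho$.
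\end{theorem}

\noindent This determines $NS_r(X;\bZ)$ whenever the middle cohomology of $Y$ satisfies the integral Hodge conjecture (Corollary \ref{cor1}). No Hodge-theoretic hypothesis on $X$ is needed, and the bound on $d$ involves only $m$ and $\delta$. The bound $d\geq\delta+1$ of the even case cannot suffice here, since quintic threefolds contain lines. The same example shows that our bound is sharp for $m=3$ and $Z=\emptyset$.

The method also strengthens the inclusion underlying (\ref{even}), at the cost of a larger degree. Algebraic classes may be replaced by all classes supported on a divisor, and $\bZ$ by any coefficient group.

\begin{theorem}\label{coniveau}
Let $m\geq2$ be arbitrary, let $d\geq 2\delta+m+2$, and let $X\in|H^0(Y,\ic_{Z,Y}(d))|$ be very general. Let $\Lambda$ be an abelian group. Every class in $H^m(X;\Lambda)\cong H_m(X;\Lambda)$ which vanishes on a nonempty Zariski open set is the sum of a class coming from $H^m(Y;\Lambda)$ and a class coming from $H_m(Z;\Lambda)$.
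\end{theorem}

\noindent For $\Lambda=\bQ$ this is a standard consequence of the irreducibility of monodromy \cite{OS}. The point is that $\Lambda$ may have torsion.

The best statement one could hope for is that, for $d\gg0$ and every $i\geq1$,\[
NS_i(X;\bZ)=\iota^*NS_{i+1}(Y;\bZ)+\mathrm{Im}\left(A_i(Z)\to H_{2i}(X;\bZ)\right).
\]
We do not prove this. Our arguments do not reach the dimensions $i<\lfloor m/2\rfloor$. Nor do they remove the saturation in (c); the same question is left open for even $m$ in \cite{DGF}.

The proof runs as follows. Near a suitable degeneration, $X$ contains a real $m$-torus which avoids any prescribed family of proper subvarieties. A chain bounded by this torus generates $H_{m+1}(Y\setminus Z,X\setminus Z;\bZ)$ under monodromy (Section 2). This gives Theorem \ref{coniveau}. Next, first order differential equations for periods show that every $r$-cycle is, away from $Z$, the residue of a rational relative cohomology class with finite monodromy (Section 3). Such a class vanishes on the chain for weight reasons, and this forces it to be integral (Section 4). The idea of combining a degeneration with monodromy to bound coniveau with finite coefficients is due to Bloch and Esnault \cite{BE} in a $p$-adic setting, and to Gabber \cite{Gabber} for degenerating curves; see also \cite{Shen}. Section 3 is a variant of the infinitesimal method of Green and Voisin.

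\section{Thimbles and tori.}

In this section $m\geq2$ and $d\geq2\delta+m+2$.

\begin{notations}\label{not1}
(i) Put $n:=m+1$ and $e:=d-2\delta\geq m+2$. Let $R=\bigoplus R_j$ be the homogeneous coordinate ring of $\Ps^N$. Let $B$ be the span of the products of two sections of $\ic_{Z,Y}(\delta)$, and put
\[
L:=B\cdot R_e\subseteq H^0(Y,\ic_{Z,Y}(d)).
\]
We write $X_g$ for the zero locus of a section $g$, and set $Y^\circ:=Y\setminus Z$ and $X_g^\circ:=X_g\setminus Z$.

\smallskip
(ii) Fix a countable algebraically closed field of definition $k_0$ for $Z\subset Y\subseteq\Ps^N$. As $X$ is very general, we may assume $X=X_f$, where $f$ is a generic point of $H^0(Y,\ic_{Z,Y}(d))$ over $k_0$. We let $X$ move in the affine space
\[
\bA:=f+L.
\]
All members of $\bA$ have the same differential along $Z$, so they are smooth there. Let $U\subseteq\bA$ be the set of smooth members and $\mathcal X\subset Y\times\bA$ the universal hypersurface. The part $\mathcal X^\circ$ lying over $Y^\circ$ is an affine bundle over $Y^\circ$.

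\smallskip
(iii) Let $D'\subsetneq X$ be a Zariski closed set containing $Z$. Adjoin to $k_0$ the coordinates of $f$ modulo $L$, together with a transcendence basis over $k_0(f)$ of a finitely generated field of definition of $D'$. Let $k$ be the algebraic closure of the resulting field. Then $f$ is a generic point of $\bA$ over $k$, and $D'$ is defined over a finite extension of $k(f)$. The union $D$ of the conjugates of $D'$ is therefore the fibre $D_f$ of a closed set $\mathcal D\subset\mathcal X$ defined over $k$, and $\dim D=\dim D'$.

Choose a dense open set $U'\subseteq U$, defined over $k$, over which the pairs $(X_g,D_g)$ have a simultaneous log resolution. It contains $f$. The groups considered below are fibres of local systems on $U'$, and \emph{monodromy} means the action of $\pi_1(U',f)$. This group surjects onto $\pi_1(U,f)$.
\end{notations}

The triple $(Y,X_g,Z)$ is topologically locally trivial over $U$. Indeed, in local coordinates one follows the deformation $g+sP$ by the vector field $-P\,\overline{\nabla g}/|\nabla g|^2$, which vanishes on $Z$. Such fields can be glued by a partition of unity.

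Since $e\geq3$, the system $L$ generates the $2$-jets at each point of $Y^\circ$, and the $1$-jets at each pair of points. Hence the discriminant $\bA\setminus U$ is an irreducible hypersurface, whose general member has one node and no other singularity. For $g$ close to such a member, and a small ball $\Omega$ around the node, $H_{m+1}(\Omega,\Omega\cap X_g;\bZ)\cong\bZ$. Transporting a generator along a path in $U$ gives a class $\Delta\in H_{m+1}(Y^\circ,X^\circ;\bZ)$, called a \emph{thimble}. By irreducibility, all thimbles are conjugate up to sign. The corresponding local monodromy $\sigma$ can be taken to be supported in $\Omega$, so the Picard-Lefschetz formula \cite{La} gives
\begin{equation}\label{PL}
\sigma(\Theta)=\Theta\pm(\partial\Theta\cdot\partial\Delta)\,\Delta
\qquad\text{for all }\Theta\in H_{m+1}(Y^\circ,X^\circ;\bZ).
\end{equation}

\begin{lemma}\label{thimbles}
The group $H_{m+1}(Y^\circ,X^\circ;\bZ)$ is generated by thimbles, and
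\[
H^{m+1}(Y^\circ,X^\circ;\Lambda)=\mathrm{Hom}(H_{m+1}(Y^\circ,X^\circ;\bZ),\Lambda)
\]
for every abelian group $\Lambda$.
\end{lemma}

\begin{proof}
We may replace $X$ by $X_g$, with $g\in U$ general. We use the quasi-projective Lefschetz Theorem \cite{GM}: if $V$ is a smooth locally closed subvariety of a projective space and $V'$ is a general hyperplane section, then $H_j(V,V';\bZ)=0$ for $j<\dim V$. The system $\bC f+L$ embeds $Y^\circ$. So $H_m(Y^\circ,X_g^\circ;\bZ)=0$, which gives the second assertion.

Take $P\in L$ general, and then $g$ general. The variety
\[
\widetilde Y:=\{(y,s)\in Y\times\bC:\ (g+sP)(y)=0\}
\]
is smooth and proper over $\bC$. Its critical points are nondegenerate and lie outside $Z\times\bC$, and the trivializations above preserve $Z\times\bC$. Hence $\widetilde Y^\circ:=\widetilde Y\setminus(Z\times\bC)$ is obtained from $X_g^\circ$, up to homotopy, by attaching thimbles.

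Now $y\mapsto(y,-g(y)/P(y))$ embeds $Y^\circ\setminus X_P$ in $\widetilde Y^\circ$. So it suffices to see that the first map in the Gysin sequence
\[
H_{m+1}(Y^\circ\setminus X_P,X_g^\circ\setminus X_P)\to H_{m+1}(Y^\circ,X_g^\circ)\to H_{m-1}(X_P^\circ,X_P^\circ\cap X_g)
\]
is onto. The last group vanishes by the Lefschetz Theorem for $X_P^\circ$.
\end{proof}

\begin{lemma}\label{torus}
There is a class $\Theta\in H_{m+1}(Y^\circ,X\setminus D;\bZ)$ with the following properties.

\smallskip
(a) Some class $S\in\ker(H_m(X^\circ;\bZ)\to H_m(Y^\circ;\bZ))$ satisfies $S\cdot\partial\Theta=\pm1$.

\smallskip
(b) For some $\omega\in H^0(Y,K_Y(d))$, the period $g\mapsto\int_{\partial\Theta}\Res(\omega/g)$ is not identically zero.

\smallskip
(c) If $x\in H^{m+1}(Y,X\setminus D;\bQ)$ has weight less than $2m$ and finite monodromy orbit, then $x(\Theta)=0$.
\end{lemma}

\begin{proof}
These properties are preserved by parallel transport, so we may construct $\Theta$ at any point of $U'$.

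Fix $y\in Y^\circ$. Choose $G\in B$ and $x_0\in R_1$ not vanishing at $y$, and linear forms $x_1,\dots,x_n$ such that the $z_j:=x_j/x_0$ are local coordinates centred at $y$. For a section $g$ of $\mathcal O_Y(d)$ put $\tilde g:=g/(Gx_0^e)$. Every polynomial in $z$ of degree at most $e$ is of the form $\tilde P$ with $P\in L$. In particular some $f_*\in\bA$ satisfies $\tilde f_*=O(|z|^{e+1})$. Given a polynomial $p$ of degree at most $e$, define $f_{p,\tau}\in\bA$, for $\tau\in\bC$, by
\[
\tilde f_{p,\tau}=\tilde f_*+\tau^ep(z/\tau)+\tau^{e+1}\tilde P,
\]
where $P\in L$ is chosen so that $f_{p,1}\in U'$. Then $f_{p,\tau}\in U'$ for all but finitely many $\tau$. Uniformly for $\zeta$ in compact subsets of $\bC^n$, we have
\begin{equation}\label{rescale}
\tau^{-e}\tilde f_{p,\tau}(\tau\zeta)=p(\zeta)+O(\tau).
\end{equation}

Take first $p_0:=\zeta_1\cdots\zeta_n-1$. Let $\mathcal Y$ be the blowing-up of $Y\times\bC$ at $(y,0)$, with the strict transform of $Y\times\{0\}$ removed. It is smooth over $\bC$, and its central fibre is $\bC^n$, with coordinates $\zeta=z/\tau$. By (\ref{rescale}), the hypersurfaces $X_{f_{p_0,\tau}}$ extend to a family $\mathcal F\subset\mathcal Y$ with smooth central fibre
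\[
F=\{p_0=0\}\cong(\bC^*)^m,
\]
on which $\zeta_1,\dots,\zeta_m$ are coordinates. Remove from $\mathcal F$ the closure of the family $D_{f_{p_0,\tau}}$, taken over those $\tau\neq0$ with $f_{p_0,\tau}\in U'$, and call the result $\mathcal F'$. That closure meets $F$ in dimension less than $m$. So the central fibre $F'$ of $\mathcal F'$ is a dense Zariski open subset of $F$.

For $0<\varepsilon_1\ll\dots\ll\varepsilon_m\ll1$, the torus
\[
T_0:=\{\zeta\in F:\ |\zeta_j|=\varepsilon_j\text{ for }1\leq j\leq m\}
\]
lies in $F'$. It is the iterated tube along the flag $\{\zeta_1=0\}\supset\{\zeta_1=\zeta_2=0\}\supset\cdots$ of $\bC^m$. Evaluation on $T_0$ is thus a composition of restrictions and of $m$ residue maps. In particular it is a morphism of mixed Hodge structures
\begin{equation}\label{iterated}
H^m(F';\bQ)\to\bQ(-m).
\end{equation}
For small $\tau\neq0$ and $g=f_{p_0,\tau}$, the torus $T_0$ deforms to a torus $T\subset X_g\setminus D_g$, contained in a coordinate ball of $Y^\circ$. We let $\Theta$ be the class of a chain in this ball bounded by $T$.

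\smallskip
(a) Fix a large closed ball $\Omega\subset\bC^n$ around $T_0$. By the implicit function theorem there is $\epsilon>0$ with the following property. If $q$ is holomorphic and $|q-p_0|<\epsilon$ on $\Omega$, then $\{q=0\}$ contains a torus $T(q)$, depending continuously on $q$, obtained from $T_0$ by slightly changing $\zeta_n$. For fixed small $\tau$, the $g\in\bA$ such that $q=\tau^{-e}\tilde g(\tau\zeta)$ satisfies this inequality form a convex open set $\mathcal O_\tau$. The set $\mathcal O_\tau\cap U$ is connected, and the tori $T(q)$ form a continuous family over it. So it suffices to find $S$ at one of its points.

For small real $a>0$ consider the polynomial
\[
p_a:=\zeta_1\cdots\zeta_n\bigl(1-a(\zeta_1+\dots+\zeta_n)\bigr)-1,
\]
of degree $m+2\leq e$. We may assume $|p_a-p_0|<\epsilon/2$ on $\Omega$. On the open simplex $\{\zeta_j>0,\ a\sum\zeta_j<1\}$ the function $p_a+1$ is strictly log-concave, tends to $0$ at the boundary, and has maximum greater than $1$. Hence
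\[
S_a:=\{p_a=0\}\cap\mathbb R_{>0}^n
\]
is an $m$-sphere in the smooth locus of $\{p_a=0\}$. It meets $T(p_a)$ exactly at the point with $\zeta_j=\varepsilon_j$ for $j\leq m$. In the coordinates $\zeta_1,\dots,\zeta_m$ the two tangent spaces there are $\mathbb R^m$ and $\sqrt{-1}\,\mathbb R^m$, so the intersection number is $\pm1$. By (\ref{rescale}), for small $\tau\neq0$ the member $f_{p_a,\tau}$ belongs to $\mathcal O_\tau\cap U$, and $S_a$ deforms into it. The deformed sphere lies in a coordinate ball, so it is null-homologous in $Y^\circ$.

\smallskip
(b) Since $d\geq n+1$, the bundle $K_Y(d)$ is a quotient of the globally generated bundle $\Omega^n_{\Ps^N}(d)$. Choose $\omega$ with $\omega(y)\neq0$. By (\ref{rescale}), the period over $T$, multiplied by $\tau^{e-n}$, tends to a nonzero multiple of $\int_{T_0}\dd\zeta_1\cdots\dd\zeta_m/(\zeta_1\cdots\zeta_m)\neq0$.

\smallskip
(c) One subgroup of finite index fixes all the rational classes with finite orbit. So we can find a smooth affine curve $C$, a nonconstant map $\tau:C\to\bC$ and a point $o$ with $\tau^{-1}(0)=\{o\}$, such that $C^*:=C\setminus\{o\}$ maps to $U'$ and these classes are invariant along $C^*$. We may assume that $o$ is cut out by a regular function $u$. Pull back $\mathcal Y$ and $\mathcal F'$ to $C$, and let $\mathcal Y^*$ and $\mathcal F'^*$ be the parts over $C^*$.

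As $C^*$ has the homotopy type of a graph, $x$ extends to a class $\tilde x\in H^{m+1}(\mathcal Y^*,\mathcal F'^*;\bQ)$. By strictness of the weight filtration \cite{Hodge}, we may choose $\tilde x$ of weight less than $2m$. Cup product with the class of $\dd u/u$, followed by the residue along the smooth fibre over $o$, is a morphism of mixed Hodge structures
\[
H^{m+1}(\mathcal Y^*,\mathcal F'^*;\bQ)\to H^{m+1}(\bC^n,F';\bQ)\cong H^m(F';\bQ).
\]
The tube over a chain of $\bC^n$ bounded by $T_0$ is the product of $\Theta$ with a small circle around $o$. Hence the image of $\tilde x$ takes the value $\pm x(\Theta)$ on $T_0$. This value is zero, because the target of (\ref{iterated}) has weight $2m$.
\end{proof}

We also write $\Theta$ for its image in $H_{m+1}(Y^\circ,X^\circ;\bZ)$.

\begin{proposition}\label{generate}
Let $\Lambda$ be an abelian group, and let $K\subseteq H^{m+1}(Y^\circ,X^\circ;\Lambda)$ be a subgroup stable under monodromy. If all the elements of $K$ vanish on $\Theta$, then $K=0$.
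\end{proposition}

\begin{proof}
Since the thimbles are conjugate up to sign, the subgroup $\Lambda':=\{x(\Delta):x\in K\}$ does not depend on the thimble $\Delta$. By (\ref{PL}), it is killed by all the integers $\partial\Theta\cdot\partial\Delta$. By Lemma \ref{thimbles}, the class $S$ of Lemma \ref{torus} is an integral combination of the classes $\partial\Delta$. So $\Lambda'$ is killed by $\partial\Theta\cdot S=\pm1$. Thus $\Lambda'=0$, and $K=0$ by Lemma \ref{thimbles}.
\end{proof}

\section{Periods of relative cycles.}

In this section we keep the hypotheses of Theorem \ref{main}, and assume $\dim D\leq r$. In particular $d\geq m+3$ and $\dim D\leq m-2$.

\begin{notations}\label{not2}
(i) By Kodaira vanishing, $K_Y$ is $(m+2)$-regular as a sheaf on $\Ps^N$. Therefore the $R$-module
\[
M:=\bigoplus_{j\geq m+2}H^0(Y,K_Y(j))
\]
has a linear resolution \cite{EG}: its generators have degree $m+2$ and its relations have degree $m+3$.

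\smallskip
(ii) Put $E:=H_m(X,D;\bC)\cong H^m(X\setminus D;\bC)$. There is an exact sequence
\[
0\to H_m(X;\bC)\to E\stackrel{\partial}{\to}H_{2r}(D;\bC)\to H_{2r}(X;\bC).
\]
Monodromy acts on $H_{2r}(D;\bC)$ through a finite group, by permuting the $r$-dimensional components of $D$.

\smallskip
(iii) Since $\dim D_g\leq r\leq m-2$, the map $H^m(X_g,D_g;\bC)\to H^m(X_g;\bC)$ is an isomorphism on the steps $F^m$ and $F^{m-1}$ of the Hodge filtration. For $\omega\in M_d$ and $\theta\in M_{2d}$ one has $\Res(\omega/g)\in F^m$ and $\Res(\theta/g^2)\in F^{m-1}$ (see \cite{Voisin}). We regard these residues as relative classes. For $c\in E$, extended by parallel transport, we obtain multivalued holomorphic functions on $U'$:
\[
\Phi_c(\omega)(g):=\langle c,\Res(\omega/g)\rangle,\qquad
\Psi_c(\theta)(g):=\langle c,\Res(\theta/g^2)\rangle.
\]
Let $E_0\subseteq E$ consist of those $c$ for which all the $\Phi_c(\omega)$ vanish identically. This subspace is stable under monodromy.
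\end{notations}

By Griffiths transversality, the first derivatives of $\Res(\omega/g)$ lie in $F^{m-1}$, so they may be computed in $H^m(X_g;\bC)$. Hence, at a point $g\in U'$ and for $P\in L$,
\begin{equation}\label{rel1}
\partial_P\Phi_c(\omega)=-\Psi_c(P\omega),\qquad \Psi_c(g\omega)=\Phi_c(\omega).
\end{equation}
For $\eta\in H^0(Y,\Omega^m_Y(e))$ and $h\in H^0(Y,\mathcal O_Y(j))$, the expression
\[
\{h,\eta\}:=\dd h\wedge\eta-\tfrac je\,h\,\dd\eta
\]
does not depend on the local trivialization of $\mathcal O_Y(1)$, and defines an element of $M_{j+e}$. For $G\in B$ one has $g^2\,\dd(G\eta/g)=g\{G,\eta\}-G\{g,\eta\}$. Exact forms have zero residue, so
\begin{equation}\label{rel2}
\Psi_c(G\{g,\eta\})=\Phi_c(\{G,\eta\})\qquad\text{at }g.
\end{equation}

\begin{lemma}\label{saturated}
Let $\gp\subset R$ be the ideal of a point $y\in\Ps^N$, and let $j\geq m+2+l$ with $l\geq1$. An element of $M_j$ vanishing to order at least $l$ at $y$ belongs to $\gp^lM$. (If $y\notin Y$ the condition is empty.)
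\end{lemma}

\begin{proof}
Choose $x_0\in R_1$ not vanishing at $y$. The class of such an element in $M/\gp^lM$ is killed by a power of $x_0$. Now $R/\gp^l$ is free over $\bC[x_0]$, on generators of degree less than $l$. So the graded $\bC[x_0]$-module $M/\gp^lM$ has a presentation with relations of degree at most $m+2+l$. By the structure theorem for such modules, it has no torsion in degrees $\geq m+2+l$.
\end{proof}

\begin{proposition}\label{key}
Let $\Sigma$ be an irreducible hypersurface contained in $\bA\setminus U'$, and let $\sigma$ be a local monodromy around a general point of $\Sigma$. If $c\in E$ is an eigenvector of $\sigma$ with eigenvalue different from $1$, then $c\in E_0$.
\end{proposition}

\begin{proof}
Suppose that $c\notin E_0$. Let $t$ be a local equation of $\Sigma$ near a general point $g_0$. By the regularity of the Gauss-Manin connection \cite{ED}, we can write
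\[
\Phi_c=t^\alpha\varphi,\qquad\alpha\notin\bZ,
\]
where $\varphi$ is holomorphic near $g_0$, has values in the dual of $M_d$, and $\varphi_0:=\varphi(g_0)\neq0$. We will show that $\Sigma$ is the discriminant, and then that $\alpha=r$.

\smallskip
\emph{Step 1: $\varphi_0$ is evaluation at a point of $Y$.}
Let $\xi\in L^*$ be the differential of $t$ at $g_0$, and choose $G\in B$ with $\xi(GR_e)\neq0$. Since $M_{d+e}=R_eM_d$, the first equation in (\ref{rel1}) shows that $t^{1-\alpha}\Psi_c(G\theta)$ is holomorphic near $g_0$ for all $\theta\in M_{d+e}$. Its value $\psi(\theta)$ at $g_0$ is linear in $\theta$, and
\begin{equation}\label{rankone}
\psi(Q\omega)=-\alpha\,\xi(GQ)\,\varphi_0(\omega)\qquad(Q\in R_e,\ \omega\in M_d).
\end{equation}
For $x,x'\in R_1$, $Q'\in R_{e-1}$ and $\omega'\in M_{d-1}$, it follows that
\[
\xi(GQ'x)\,\varphi_0(x'\omega')=\xi(GQ'x')\,\varphi_0(x\omega').
\]
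Consider the two families of linear forms $x\mapsto\xi(GQ'x)$ and $x\mapsto\varphi_0(x\omega')$ on $R_1$. Each contains a nonzero form; for the second one we use $M_d=R_1M_{d-1}$. By the last identity, all these forms are multiples of a single one, which defines a point $y\in\Ps^N$. If $\gp$ is its ideal, then $\xi(G\gp_e)=0$ and $\varphi_0((\gp M)_d)=0$. By Lemma \ref{saturated}, $y\in Y$ and $\varphi_0$ is a nonzero multiple of evaluation at $y$. By (\ref{rankone}), so is $\psi$.

\smallskip
\emph{Step 2: $y$ is a singular point of $X_{g_0}$.}
For $\omega_0\in M_e$, (\ref{rel1}) gives $\Psi_c(Gg\omega_0)=\Phi_c(G\omega_0)$ at $g$. Multiply this equation and (\ref{rel2}) by $t^{1-\alpha}$, and let $g$ tend to $g_0$. We find that $g_0\omega_0$ and $\{g_0,\eta\}$ vanish at $y$, for all $\omega_0$ and $\eta$. The bundles $K_Y(e)$ and $\Omega_Y^m(e)$ are globally generated, as quotients of $\Omega^{m+1}_{\Ps^N}(e)$ and $\Omega^m_{\Ps^N}(e)$. Hence $g_0$ and $\dd g_0$ vanish at $y$. So $\Sigma$ is the discriminant, and $y\in Y^\circ$ is the unique node of $X_{g_0}$.

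\smallskip
\emph{Step 3: the exponent.}
Choose now $G\in B$ and $x_0\in R_1$ not vanishing at $y$, and put $P_0:=Gx_0^e$. For $g$ near $g_0$, let $y(g)$ be the critical point of $g/P_0$ near $y$. We may take for $t(g)$ the critical value, so that
\[
\partial_Pt=(P/P_0)(y(g)).
\]
Along the line $g_s:=g_0+sP_0$ we have $y(g_s)=y$ and $t=s$. Fix $\omega=G\omega_0$, with $\omega_0\in M_e$ not vanishing at $y$. Steps 1 and 2 apply at all points $g\in\Sigma$ near $g_0$, and give
\begin{equation}\label{evaluation}
\varphi(g)(\omega')=b(g)\,(\omega'/\omega)(y(g)),\qquad b(g_0)\neq0.
\end{equation}

The section $g_0\omega_0$ vanishes to order two at $y$. By Lemma \ref{saturated} it lies in $(\gp^2M)_{d+e}=\gp_e\cdot(\gp M)_d$. Therefore
\begin{equation}\label{products}
g_0\,\omega=\sum_{j\geq1}P_j\omega_j,
\end{equation}
with $P_j\in L$ and $\omega_j\in M_d$ all vanishing at $y$. At the point $g_s$, equations (\ref{rel1}) give
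\[
\Phi_c(\omega)=\Psi_c(g_s\omega)=-s\,\partial_{P_0}\Phi_c(\omega)-\sum_{j\geq1}\partial_{P_j}\Phi_c(\omega_j).
\]
For $j\geq1$ the derivative $\partial_{P_j}t$ vanishes along the line $g_s$. Dividing by $s^\alpha$ and letting $s$ tend to $0$, we get
\[
(1+\alpha)\,b(g_0)=-\sum_{j\geq1}\bigl(\partial_{P_j}\varphi(\omega_j)\bigr)(g_0).
\]
These $P_j$ are tangent to $\Sigma$ at $g_0$, so the right side can be computed from (\ref{evaluation}). In local coordinates at $y$, let $H$ be the Hessian matrix of $g_0/P_0$, and let $u_j$ and $v_j$ be the gradients of $P_j/P_0$ and $\omega_j/\omega$. Then $\partial_{P_j}y(g)=-H^{-1}u_j$ at $g_0$, and so
\[
1+\alpha=\sum_jv_j^{T}H^{-1}u_j.
\]
On the other hand, (\ref{products}) gives $H=\sum_j(u_jv_j^T+v_ju_j^T)$. Multiplying by $H^{-1}$ and taking traces, we obtain $n=2(1+\alpha)$. Thus $\alpha=r\in\bZ$, a contradiction.
\end{proof}

\begin{corollary}\label{trivial}
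(a) Monodromy acts trivially on $E/(E_0+H_m(X;\bC))$.

(b) The subspace $E_0\cap H_m(X;\bC)$ of $H_m(X;\bC)\cong H^m(X;\bC)$ maps to zero in $H^{m+1}(Y^\circ,X^\circ;\bC)$.
\end{corollary}

\begin{proof}
(a) Since $\bA$ is simply connected, the local monodromies $\sigma$ of Proposition \ref{key} generate $\pi_1(U',f)$. As $m$ is odd, each $\sigma$ is unipotent on $H_m(X;\bC)$. It has finite order on $E/H_m(X;\bC)$. So its generalized eigenspaces in $E$ for the eigenvalues different from $1$ are eigenspaces, and they lie in $E_0$. On the quotient in question, $\sigma$ is therefore unipotent and of finite order.

(b) Otherwise, by Lemma \ref{thimbles}, some $c$ in this subspace satisfies $c\cdot\partial\Delta\neq0$ for some thimble $\Delta$. By the Picard-Lefschetz formula, $E_0$ contains the class of $\partial\Delta$, hence the boundaries of all thimbles. Then it contains $\partial\Theta$, which contradicts Lemma \ref{torus}, (b).
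\end{proof}

Let $\mathcal C$ be the free abelian group on the $r$-dimensional components of $D$ not contained in $Z$. Since $2\dim Z<m$, we have $H^j(Y,Y^\circ;\Lambda)=0$ for $j\leq m+2$. So $Y$ and $Y^\circ$ may be interchanged in absolute and relative cohomology of degree $m+1$. Moreover $H^j(X^\circ,X\setminus D;\Lambda)$ is zero for $j=m$, and equals $\mathcal C\otimes\Lambda$ for $j=m+1$. We get an exact sequence
\begin{equation}\label{residue}
0\to H^{m+1}(Y^\circ,X^\circ;\Lambda)\to H^{m+1}(Y,X\setminus D;\Lambda)\stackrel{\res}{\longrightarrow}\mathcal C\otimes\Lambda.
\end{equation}
Denote by $I\subseteq H^{m+1}(Y,X\setminus D;\bQ)$ the subspace of classes with finite monodromy orbit.

\begin{proposition}\label{rational}
(a) Every element of $I$ vanishes on $\Theta$.

(b) The map $\res:I\to\mathcal C\otimes\bQ$ is bijective, and $I$ consists of Hodge classes of type $(r+1,r+1)$.

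(c) The image of $I$ in $H^{m+1}(Y;\bQ)$ is contained in $NS_{r+1}(Y;\bQ)$.
\end{proposition}

\begin{proof}
The group $H^{m+1}(Y,X\setminus D;\bQ)$ is an iterated extension of subquotients of $H^m(X;\bQ)$, $H^{m+1}(X,X\setminus D;\bQ)$ and $H^{m+1}(Y;\bQ)$. Its weights are thus at most $m+1<2m$, and (a) follows from Lemma \ref{torus}, (c).

By (a), (\ref{residue}) and Proposition \ref{generate}, $\res$ is injective on $I$. The theorem of the fixed part \cite{SZ}, applied on a finite cover of $U'$, says that $I$ is a mixed Hodge substructure. Since it embeds in $\mathcal C\otimes\bQ$, it is of type $(r+1,r+1)$.

It remains to lift every $\Gamma\in\mathcal C\otimes\bQ$ to an element of $I$ whose image on $Y$ is algebraic. Averaging over the finite monodromy group of $\mathcal C$ reduces this to two cases.

\smallskip
\emph{The cycle $\Gamma$ is invariant.} Then it is the fibre of a rational cycle of codimension $r+1$ on $\mathcal X^\circ$, supported on $\mathcal D$. The inclusion $\mathcal X^\circ\subset Y^\circ\times\bA$ is a homotopy equivalence, so
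\[
H^{m+1}(Y^\circ\times\bA,\mathcal X^\circ\setminus\mathcal D;\bQ)\cong H^{m+1}(\mathcal X^\circ,\mathcal X^\circ\setminus\mathcal D;\bQ).
\]
Lift the class of the cycle through this isomorphism, and restrict to the fibre over $f$. We obtain an invariant class with residue $\Gamma$. Its image in $H^{m+1}(Y^\circ;\bQ)=H^{m+1}(Y;\bQ)$ is algebraic, because pull-back along the affine bundle $\mathcal X^\circ\to Y^\circ$ is onto on Chow groups (\cite{Fulton}, Proposition 1.9).

\smallskip
\emph{The average of $\Gamma$ is zero.} Monodromy is trivial on $H_{2r}(X;\bC)\cong H_{2r}(Y;\bC)$. So $\Gamma$ is homologous to zero, and $\Gamma=\partial c$ for some $c\in E$. By Corollary \ref{trivial}, (a), the class of $\Gamma$ in $\partial E/\partial E_0$ equals that of its average. Hence we may take $c\in E_0$. Let $x$ be the image of $c\in H^m(X\setminus D;\bC)$ in $H^{m+1}(Y,X\setminus D;\bC)$. It has residue $\pm\Gamma$ and restricts to zero on $Y$. If $\gamma\in\pi_1(U',f)$ fixes $\Gamma$, then $\gamma c-c\in E_0\cap H_m(X;\bC)$, so $\gamma x=x$ by Corollary \ref{trivial}, (b). Thus $x\in I\otimes\bC$. Finally $x$ is rational, since its residue is rational and $\res$ is injective on $I$.
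\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{coniveau}.}

\begin{proof}[Proof of Theorem \ref{coniveau}]
Suppose that $\gamma\in H^m(X;\Lambda)$ vanishes outside a proper closed set $D'\supseteq Z$, and let $D$ be as in Notations \ref{not1}. The kernel of $H^m(X;\Lambda)\to H^m(X\setminus D;\Lambda)$ contains $\gamma$ and is stable under monodromy. Its image in $H^{m+1}(Y^\circ,X^\circ;\Lambda)$ vanishes on $\Theta$, because $\partial\Theta$ is a cycle in $X\setminus D$. By Proposition \ref{generate} this image is zero. So $\gamma|_{X^\circ}$ comes from $H^m(Y^\circ;\Lambda)$, which equals $H^m(Y;\Lambda)$ since $2\dim Z\leq m$. We conclude with the exact sequence $H_m(Z;\Lambda)\to H^m(X;\Lambda)\to H^m(X^\circ;\Lambda)$.
\end{proof}

From now on $m=2r+1$. If $D\subset X$ is closed of dimension at most $r$, then $H^{m+1}(X,X\setminus D;\bZ)$ is the group of $r$-cycles supported on $D$.

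\begin{lemma}\label{deligne}
Let $\Gamma$ be an $r$-cycle supported on $D$. Then $\cl(\Gamma)\in\iota^*\Del(Y)$ if and only if $\Gamma$ is the image of a class in $H^{m+1}(Y,X\setminus D;\bZ)$ whose complexification lies in $F^{r+1}$.
\end{lemma}

\begin{proof}
We use Deligne-Beilinson cohomology with coefficients in $\bZ(r+1)$, see \cite{EV}. There is an exact sequence
\[
H_{\mathcal D}^{m+1}(Y,X\setminus D)\to H_{\mathcal D}^{m+1}(X,X\setminus D)\to H_{\mathcal D}^{m+2}(Y,X).
\]
The middle group is again the group of $r$-cycles supported on $D$. The first group surjects onto the integral classes lying in $F^{r+1}$. The second map is $\cl$ followed by the boundary map of the pair $(Y,X)$, whose kernel is $\iota^*\Del(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Suppose that $\sum n_j\cl(Z_j)\in\iota^*\Del(Y)$. By Lemma \ref{deligne} with $D=Z$, the cycle $\sum n_jZ_j$ is the image of a Hodge class $x\in H^{m+1}(Y,X^\circ;\bQ)$ of type $(r+1,r+1)$. Since $X$ is very general, the space of such Hodge classes is stable under monodromy; the exceptional $X$ form a countable union of proper algebraic subsets \cite{BPS}. The map
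\[
H^{m+1}(Y,X^\circ;\bQ)\to H^{m+1}(Y;\bQ)\oplus H_{2r}(Z;\bQ)
\]
is injective on that space, because its kernel comes from $H^m(X;\bQ)$ and so has odd weight. Monodromy is trivial on the target, hence $x$ is invariant. For $D=Z$ we have $\mathcal C=0$, so $I=0$ by Proposition \ref{rational}. Therefore $x=0$, and all the $n_j$ vanish.

\smallskip
(b) and (c) Let $\Gamma\subset X$ be an irreducible subvariety of dimension $r$, not contained in $Z$. Apply Notations \ref{not1} with $D'=Z\cup\Gamma$, so that $\Gamma\in\mathcal C$. Put
\[
I':=\{x\in I:\ \res(x)\in\mathcal C\},
\]
and let $K$ be the image of $I'$ in $H^{m+1}(Y,X\setminus D;\bQ/\bZ)$. The elements of $K$ have zero residue, so $K\subseteq H^{m+1}(Y^\circ,X^\circ;\bQ/\bZ)$ by (\ref{residue}). The group $K$ is stable under monodromy, and it vanishes on $\Theta$ by Proposition \ref{rational}, (a). Hence $K=0$ by Proposition \ref{generate}. In other words, every element of $I'$ comes from an integral class.

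By Proposition \ref{rational}, (b), there is therefore a class $x\in H^{m+1}(Y,X\setminus D;\bZ)$ whose rational image lies in $I$ and has residue $\Gamma$. As the group of cycles is torsion-free, the image of $x$ in $H^{m+1}(X,X\setminus D;\bZ)$ is of the form
\[
\Gamma+\sum_jn_jZ_j,\qquad n_j\in\bZ.
\]
Since $x$ is a Hodge class, Lemma \ref{deligne} gives $\cl(\Gamma)+\sum n_j\cl(Z_j)\in\iota^*\Del(Y)$. Together with (a), this proves (b).

Finally, let $\beta\in H^{m+1}(Y;\bZ)$ be the image of $x$. Then $\iota^*\beta$ is the cohomology class of $\Gamma+\sum n_jZ_j$, and $\beta\in\overline{NS}_{r+1}(Y;\bZ)$ by Proposition \ref{rational}, (c). This proves (c).
\end{proof}

\begin{corollary}\label{cor1}
In the situation of Theorem \ref{main}, suppose that $NS_{r+1}(Y;\bZ)=\overline{NS}_{r+1}(Y;\bZ)$. This holds, for instance, if the integral Hodge classes in $H^{m+1}(Y;\bZ)$ are algebraic. Then
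\[
NS_r(X;\bZ)=\iota^*NS_{r+1}(Y;\bZ)+\bZ Z_1+\dots+\bZ Z_\rho.
\]
For $Y=\Ps^{2r+2}$, the greatest common divisor of the degrees of the $r$-dimensional subvarieties of $X$ is $\gcd(d,\deg Z_1,\dots,\deg Z_\rho)$, and the image of the Abel-Jacobi map on homologically trivial $r$-cycles is free abelian of rank $\rho$.
\end{corollary}

\begin{proof}
The equality follows from (c), and it gives the assertion on degrees. For $Y=\Ps^{2r+2}$, the group $\Del(Y)$ is generated by the class of a linear subspace. So by (a) and (b), $\cl(A_r(X))$ is free of rank $\rho+1$. The Abel-Jacobi image is the kernel of its nonzero map to $H_{2r}(X;\bZ)\cong\bZ$.
\end{proof}

\begin{corollary}\label{cor2}
In the situation of Theorem \ref{main}, consider the quotient of $A_r(X)$ by $\iota^*A_{r+1}(Y)$ and by algebraic equivalence. The cycles $Z_1,\dots,Z_\rho$ form a basis of a free direct summand of this quotient.
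\end{corollary}

\begin{proof}
By (a) and (b) there is a homomorphism $A_r(X)\to\bZ^\rho$ which sends the $Z_j$ to the standard basis and kills $\iota^*A_{r+1}(Y)$. It also kills the algebraically trivial cycles, since they form a divisible group.
\end{proof}

\begin{remark}
If $Z$ is smooth, $2\delta$ may be replaced by $\delta$ in Theorem \ref{main}. We took products in the definition of $B$ only to ensure that the members of $\bA$ singular at a point of $Z$ have codimension at least two. For smooth $Z$ this already holds with $B=H^0(Y,\ic_{Z,Y}(\delta))$ and $e=d-\delta$. Indeed $\dim Z\leq r$, while $L$ then generates the twisted conormal bundle of $Z$, which has rank at least $r+2$.
\end{remark}

\end{document}
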